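# Beating the Cairo–Grossi–Rizzi Tradeoff for Undirected Diameter

Claude

*Autonomous unpublished manuscript*

## Abstract

Since 2016, the best tradeoff for approximating the diameter of a sparse undirected graph has been that of Cairo, Grossi and Rizzi: ratio $2-2^{-k}$ in time $\tilde O(m^{1+1/(k+1)})$, up to a small additive error. For any smaller ratio, the best known time jumps to $m^{1+1/k}$. Under the Strong Exponential Time Hypothesis (SETH) this jump is necessary for $k=1$. It has been open whether it is necessary for any $k\ge2$.

We show that it is never necessary. For every $k\ge 2$ we obtain a ratio strictly below $2-2^{-k}$, with the same kind of additive error, in time $\tilde O(m^{1+1/(k+0.23)})$. In the first open case we do considerably better. We give a $1.72$-approximation in time $\tilde O(m^{1.481})$ for weighted graphs, with no additive error. No ratio below $7/4$ was previously known in time $O(m^{3/2-\delta})$, and SETH rules out ratios below $5/3$. The algorithms grow small balls from both ends of a shortest path, and cross the short gap between them using distance oracle techniques and fast matrix multiplication.

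## 1 Introduction

The *diameter* of a graph is the largest distance between two of its vertices. In a sparse graph with $m$ edges, computing it exactly takes $m^{2-o(1)}$ time under SETH [RV13], while one shortest-path search gives a 2-approximation. A central question in fine-grained approximation is what lies between these extremes.

Building on [ACIM99], Roditty and Vassilevska Williams [RV13] and Chechik et al. [CLR+14] obtained ratio $3/2$ in time $\tilde O(m^{3/2})$. For undirected $n$-vertex graphs, Cairo, Grossi and Rizzi [CGR16] extended this to ratio $2-2^{-k}$ in time $\tilde O(mn^{1/(k+1)})$, with additive error at most the largest edge weight. We call this the CGR scheme.

The scheme has not been improved on sparse graphs. Kirkpatrick, Roditty, Qi and Vassilevska Williams [KRQV26] recently derandomized it. They also gave an almost $5/3$-approximation in time $\tilde O(nm^{3/5})$, which is a gain on denser graphs. Abboud, Dalirrooyfard, Li and Vassilevska Williams [ADLV23] went below $m^{3/2}$ in directed graphs, at ratio $7/4$ and above.

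On the hardness side, the line of work [RV13, BRS+18, Li21, DW21, Bon21] led to the theorem of Dalirrooyfard, Li and Vassilevska Williams [DLV21]. Under SETH, ratio $2-1/k-\varepsilon$ needs time $m^{1+1/(k-1)-o(1)}$, even in undirected unweighted graphs. Li [Li21] showed that nondeterministic versions of SETH rule out stronger reductions from SETH. Thus the two curves first separate at running times just below $m^{3/2}$, where ratios below $5/3$ are hard and the best known ratio is $7/4$.

| Ratio | Previous exponent | This paper | SETH lower bound |
|---|---|---|---|
| $91/53<1.717$ | $3/2$ | $1.499$ | $4/3$ |
| $43/25=1.72$ | $3/2$ | $1.481$ | $4/3$ |
| just below $7/4$ | $3/2$ | $1.449$ | $4/3$ |
| just below $15/8$ | $4/3$ | $1.310$ | $8/7$ |
| just below $2-2^{-k}$ | $1+\frac1k$ | $1+\frac1{k+0.23}$ | $1+\frac1{2^k-1}$ |

*Table 1: Exponents of $m$ for sparse undirected graphs. The algorithms in the last two rows allow an additive error of one edge weight.*

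The ratio $7/4$ is a natural stopping point. Below $m^{3/2}$ time, one can find about $\sqrt m$ *terminals*, two of which are near the ends of a diameter. One can also find a radius up to which the balls around these two terminals are small. At ratio $7/4$, two such balls just cover a shortest path, so one can test whether two terminals are close by intersecting their balls [ADLV23]. Below $7/4$ the balls no longer meet, and we have no control over the graph between them.

Our starting point is that the uncovered part of the path is short compared with the error we can tolerate. It therefore suffices to estimate its length within a constant factor, and undirected graphs allow this. We call an algorithm an *$(\alpha,\gamma)$-approximation* if it returns two vertices whose distance $\hat D$ satisfies $\mathrm{diam}\le\alpha\hat D+\gamma$. Let $\omega$ be the matrix multiplication exponent and $W$ the largest edge weight.

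**Theorem 1.1.** *For every $0<\theta<\frac{3-\omega}{\omega+1}$ there is $c>0$ such that the following holds for all integers $k\ge2$. The diameter of an undirected graph has a randomized*
$$\Big(2-\frac1{2^k-c/k},\ W\Big)\text{-approximation}$$
*running in time $\tilde O(m^{1+1/(k+\theta)})$. For $k=2$ there is no additive error.*

**Theorem 1.2.** *The diameter of a weighted undirected graph has a randomized $(43/25,0)$-approximation running in time $\tilde O(m^{1.481})$, and a $(91/53,0)$-approximation running in time $\tilde O(m^{1.499})$. More generally, for every integer $j\ge1$ with $\omega<2+1/j$, ratio $\frac{24j+19}{14j+11}$ is achievable in time $O(m^{3/2-\delta})$ for some $\delta>0$. If $\omega=2$, these ratios tend to $12/7$.*

The numerical values use the recent bound $\omega\le9/4$ [Ope26, Pas26], but the conclusion does not depend on it. The older bound $\omega<2.372$ [ADV+25] gives $\theta=0.18$, and ratio $43/25$ in time $\tilde O(m^{1.487})$.

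It follows that the CGR tradeoff is not optimal at any step $k\ge2$. Under SETH, the threshold ratio for time $O(m^{3/2-\delta})$ now lies between $5/3$ and $1.717$. We do not close the gap to the lower bounds. Ratio $5/3$ remains open, and for large $k$ our gain in the ratio is a lower-order term.

Several ingredients come from earlier work. We find the terminals as in [CGR16]. Comparing all pairs from two covering sets appears in the nondeterministic algorithms of [Li21], and doing so by matrix multiplication is from [ADLV23]. Sampled hierarchies, nearest-landmark lists and ball intersections come from the literature on approximate distances [CZ01, TZ05, BK10, PR14], whose relevance to diameter was stressed in [KRQV26]. Our thinning step resembles the cluster-size reduction of [TZ01]. The new parts are the reduction that confines the stretch to the middle of the path, and the algorithms that cross this middle part.

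**Outline.** Section 2 sets up our tools. Section 3 treats $k=2$ and proves Theorem 1.2. Section 4 explains what changes for larger $k$, and Section 5 proves Theorem 1.1.

## 2 Preliminaries

**Graphs.** Graphs are connected and undirected, with integer weights in $[0,W]$, where $W$ is polynomially bounded. We write $d$ for distance and $\Delta$ for the diameter. As in [CLR+14, ADLV23], we replace each vertex by a path of weight-0 edges with one vertex per incident edge. This preserves distances. So from now on the maximum degree is 3, and the number of vertices is $n=O(m)$.

The notation $\tilde O$ hides logarithmic factors and constants depending on fixed parameters. All guarantees hold with high probability. We let $\bar\omega$ denote a constant larger than $\omega$. By cutting into square blocks, a $p\times q$ Boolean matrix can be multiplied by a $q\times q'$ one in time $\tilde O(\lceil q/p\rceil\lceil q'/p\rceil p^{\bar\omega})$.

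**Tests.** An *$(\alpha,\gamma)$-test* for an integer $D\ge1$ either returns two vertices at distance more than $D$, or accepts. It may accept only if $\Delta\le\alpha D+\gamma$.

Tests give approximations by binary search. If $\Delta>0$, maintain a pair at distance more than $lo$, together with the inequality $\Delta\le\alpha\cdot hi+\gamma$. Start with $lo=0$ and $hi=nW$. When $hi=lo+1$, the pair is at distance at least $hi$, as required.

To *probe* a vertex is to run Dijkstra's algorithm from it. If a probe finds a distance above $D$, the test stops and returns that pair. We may therefore assume that every probed vertex has eccentricity at most $D$. Fix $a,a'$ with $d(a,a')=\Delta$. By the triangle inequality,
$$d(v,a),\ d(v,a')\ \ge\ \Delta-D\qquad\text{for every probed vertex }v.\tag{1}$$

**Points and samples.** We regard each edge as a segment whose length is its weight. A *point* $z$ is an edge together with a position on it. For an endpoint $u$ of that edge, $|uz|$ is the length from $u$ to $z$ along the edge. Distances extend to points in the usual way. The *ball* $B(z,r)$ is the set of **vertices** within distance $r$ of $z$.

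For $s\ge1$, the sample $A(s)$ contains each vertex independently with probability $\min\{1,C\log n/s\}$, where $C$ is a large constant. In particular $A(1)=V$.

**Lemma 2.1.** *With high probability, $|A(s)|=\tilde O(1+n/s)$, every ball with at least $s$ vertices meets $A(s)$, and every ball $B$ contains $\tilde O(1+|B|/s)$ vertices of $A(s)$.*

*Proof.* A ball around a point is a union of two possibly empty balls around the endpoints of its edge. So there are $O(n^3)$ distinct balls. Apply a Chernoff bound and a union bound. ∎

**Labelings.** The following notion records walks that may end in the middle of an edge.

**Definition 2.2.** A *labeling* $L$ assigns to each vertex $u$ a set $L(u)$ of pairs $(c,\lambda)$, where $c$ is a vertex and $\lambda\ge d(c,u)$. Its *width* is $\max_u|L(u)|$. We say that $L$ *brings $c$ to a point $z$ within $\lambda$* if some endpoint $u$ of the edge of $z$ has a pair $(c,\lambda')\in L(u)$ with $\lambda'+|uz|\le\lambda$.

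**Lemma 2.3.** *The following operations are available.*

1. *$\mathrm{Near}(U,q)$ takes time $\tilde O(nq)$ and labels each vertex with its $q$ nearest vertices of $U$ and their distances. If $|U\cap B(z,r)|\le q$, it brings every $c\in U\cap B(z,r)$ to $z$ within $d(c,z)$. Moreover, $\mathrm{Near}(U,1)$ brings some $c\in U$ to $z$ within $d(z,U)$.*
2. *For $L$ of width $q$ and $s\ge1$, $\mathrm{Extend}(L,s)$ takes time $\tilde O(nqs)$ and returns a labeling of width $O(qs)$ that contains $L$. Suppose $L$ brings $c$ to $z$ within $\lambda$, $d(z,z')\le r$, and $|B(z',r)|\le s$. Then the new labeling brings $c$ to $z'$ within $\lambda+r$.*
3. *For $L,L'$ of widths $q,q'$, $\mathrm{Join}(L,L')$ takes time $\tilde O(nqq')$. It returns a table with $\tilde O(nqq')$ finite entries satisfying $J(c,c')\ge d(c,c')$. If $L$ brings $c$ and $L'$ brings $c'$ to the same point, within $\lambda$ and $\lambda'$ respectively, then $J(c,c')\le\lambda+\lambda'$.*

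*Proof.* (1) This computation is standard [RTZ05]. Order $U$ at each vertex by distance, breaking ties by index. If $c$ is among the first $q$ at $u$, it is among the first $q$ at every vertex of a shortest $c$–$u$ path. So it suffices to run Dijkstra's algorithm from all of $U$ with keys (distance, index of source), letting each vertex accept its first $q$ distinct sources.

Given $c\in U\cap B(z,r)$, choose the endpoint $u$ with $d(c,z)=d(c,u)+|uz|$. Every vertex preceding $c$ at $u$ also lies in $B(z,r)$, so $c$ is among the first $q$. For the last claim, choose $u$ in this way for a vertex of $U$ nearest to $z$, and take the first vertex at $u$.

(2) Compute $\mathrm{Near}(V,\lceil s\rceil)$. Consider each vertex $u$, each $w$ listed at $u$, and each $w'$ equal or adjacent to $w$. Copy the original pairs of $L(w')$ to $u$, increasing their lengths by that of the walk $w'\to w\to u$. Also keep all original pairs.

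Suppose $L$ brings $c$ to $z$ through the endpoint $w'$. If a shortest $z$–$z'$ path stays inside the edge of $z$, the original pair suffices. Otherwise the path leaves through an endpoint $w\in B(z',r)$. By part (1), $w$ is listed at an endpoint $u$ of the edge of $z'$ with $d(w,u)+|uz'|=d(w,z')$. The step $w'\to w$ has length at most $|w'z|+|wz|$, so the pair copied to $u$ suffices.

(3) For each edge and each choice of its endpoints $u,u'$, possibly equal, combine every pair of $L(u)$ with every pair of $L'(u')$. Add the edge weight if $u\ne u'$, and keep the smallest sum for each $(c,c')$. The added weight is at most $|uz|+|u'z|$ for any point $z$ of the edge. ∎

**Marking.** We reduce diameter approximation to the following problem.

**Definition 2.4.** We are given $R,\ell>0$ and a set $X$ of terminals with *congestion* $\mu$, meaning that every vertex has at most $\mu$ terminals within distance $R$. A *marking of stretch $K$* marks every pair of terminals at distance at most $2R+\ell$, and no pair at distance more than $2R+K\ell$.

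The stretch applies only to $\ell$. Suppose $d(x,y)\le2R+\ell$, and fix a shortest $x$–$y$ path. For $t\in[0,\ell]$, let $z(t)$ be its point at distance $\min\{R+t,d(x,y)\}$ from $x$. Then
$$d(x,z(0))\le R,\qquad d(y,z(\ell))\le R,\qquad d(z(t),z(t'))\le|t-t'|.\tag{2}$$
We use only these properties, which are symmetric under exchanging $x$ with $y$ and $t$ with $\ell-t$.

Put $L_0=\mathrm{Near}(X,\mu)$. It lists at each vertex all terminals within distance $R$. Hence it brings $x$ to $z(0)$ and $y$ to $z(\ell)$, both within $R$. We also write $L[s]=\mathrm{Extend}(L_0,s)$.

## 3 Main theorem for $k=2$

We first reduce testing to marking, in a form that Section 5 reuses. We then give the marking algorithm and combine the two.

### 3.1 From diameter to marking

**Lemma 3.1.** *Let $0<\varepsilon<1$, $K>1$ and $1\le N\le n$, and let $r,R,\ell>0$ satisfy*
$$R+r=(1-\varepsilon)D,\qquad 2R+\ell=D,\qquad K\ell=\varepsilon D.\tag{3}$$
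*Suppose every vertex is within distance $r$ of a given set $X$. Then a $(2-\varepsilon,0)$-test for $D$ takes time $\tilde O(nN+n|X|/N)$, plus one marking of stretch $K$ on a subset of $X$ with congestion $\mu=\lceil|X|/N\rceil$.*

*Proof.* The test has three steps.

1. Probe every vertex of $A(n/N)$, and delete all terminals within distance $R$ of a probed vertex. Each remaining terminal $x$ has $|B(x,R)|<n/N$ by Lemma 2.1. Compute these balls.
2. Go through the vertices $v$ in any order. If more than $\mu$ remaining terminals are within distance $R$ of $v$, probe $v$ and delete them.
3. Compute a marking of the remaining terminals. Accept if all pairs are marked, and otherwise return an unmarked pair.

Step 1 makes $\tilde O(N)$ probes, and computing the balls takes $\tilde O(n|X|/N)$ time. Step 2 makes at most $N$ probes and leaves congestion $\mu$. An unmarked pair is at distance more than $2R+\ell=D$, so any returned pair is valid.

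It remains to show that the test does not accept when $\Delta>(2-\varepsilon)D$. Choose $x,y\in X$ within distance $r$ of $a,a'$, respectively. By (1), every probed vertex is at distance more than $R+r$ from both $a$ and $a'$. It is thus at distance more than $R$ from $x$ and $y$, so neither terminal is deleted. Finally,
$$d(x,y)>(2-\varepsilon)D-2r=2R+K\ell,$$
so this pair is not marked. ∎

For an integer $k\ge2$ we use the parameters
$$\varepsilon=\frac1{2^k-1/K},\qquad r=(2^{k-1}-1)\varepsilon D,\qquad R=(1-2^{k-1}\varepsilon)D,\qquad \ell=\frac{\varepsilon D}K.\tag{4}$$
Since $2^k\varepsilon=1+\varepsilon/K$, they are positive and satisfy (3). For $k=2$, every finite stretch $K$ gives a ratio $2-\varepsilon$ below $7/4$, and the ratio would tend to $5/3$ as $K\to1$.

### 3.2 Marking with stretch close to 2

**Lemma 3.2.** *Let $j\ge1$ be an integer, let $\eta>0$, and put $\beta=(\frac12-(4j+7)\eta)/j$. Assume*
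$$\beta\ge(4j+6)\eta,\qquad \bar\omega(\tfrac12+\eta)+(4j+2)\eta\le1+\beta,\qquad \bar\omega(\tfrac12+\eta)+\tfrac52\eta\le\tfrac54.\tag{5}$$
*If $|X|=\tilde O(n^{1/2+\eta})$ and $\mu=\tilde O(n^{2\eta})$, then a marking of stretch $K=\frac{4j+3}{2j+1}$ can be computed in time $\tilde O(n^{3/2-\eta})$.*

The idea is that a small ball lets us carry terminals further along the path, while a large ball contains a sampled vertex at which they can meet. On a first reading one may take $j=1$.

*Proof.* Put $\rho=\ell/(2j+1)$ and $\tau=(j+1)\rho$, so that $K\ell=\ell+2\tau$. Note that $K>2$ and $\tau>\ell/2$. Define the size thresholds
$$T=n^{1/2+\eta},\qquad f=n^{1/4-5\eta/2},\qquad b=n^\beta,\qquad s_i=n^{1/2-3\eta-4\eta(j+1-i)}\quad(0\le i\le j+1).$$
They satisfy $b^j=s_0$ and $s_i=n^{4\eta}s_{i-1}$. Draw a sample $A(s)$ for each threshold $s$.

For $s\in\{b,s_1,\dots,s_{j+1}\}$, let $C[s]=\mathrm{Near}(A(s),q)$. Here $q=\tilde O(T/s)$ is the bound from Lemma 2.1 for balls with at most $T$ vertices. Let $L^*$ be the result of applying $\mathrm{Extend}(\cdot,b)$ to $L_0$ a total of $j$ times. It has width $O(\mu s_0)$.

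Let $J,J'$ be tables of upper bounds on distances from $X$ to a set $U$. To *meet* them at $(p,p')$ is to mark every pair $\{x,y\}$ for which some $c\in U$ has
$$J(x,c)\le R+p\qquad\text{and}\qquad J'(y,c)\le R+p'.$$
This takes one Boolean matrix product. If $p+p'\le K\ell$, it marks no pair at distance more than $2R+K\ell$.

**The six cases.** Fix terminals with $d(x,y)\le2R+\ell$. Their *checkpoints* are the points $z_i=z(i\rho)$ for $0\le i\le2j+1$, and the midpoint $z=z(\ell/2)$. For each case below we give a computation that marks $\{x,y\}$. The computation does not depend on $x$ and $y$, apart from the indices appearing in the case. The algorithm performs all these computations for all values of the indices, which is a constant number of computations.

**Case 1. Some checkpoint $z(t)$ has $|B(z(t),\tau)|\ge T$.** Some $c\in A(T)$ is within distance $\tau$ of $z(t)$. Compute exact distances from $A(T)$, and meet this table with itself at $(t+\tau,\ \ell-t+\tau)$. These two numbers sum to $K\ell$.

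From now on, assume that Case 1 does not apply. Lemmas 2.1 and 2.3 then give the following fact.

> $(\star)$ If $z'$ is a checkpoint and $c\in A(s)$ has $d(c,z')\le\tau$, then $C[s]$ brings $c$ to $z'$ within $d(c,z')$.

**Case 2. $|B(z,\ell/2)|\le f$.** The labeling $L[f]$ brings both $x$ and $y$ to $z$ within $R+\ell/2$. Compute $\mathrm{Join}(L[f],L[f])$ and mark the pairs whose entry is at most $2R+\ell$.

**Case 3. $f<|B(z,\ell/2)|\le s_{j+1}$.** The labeling $L[s_{j+1}]$ brings $x$ and $y$ to $z$ within $R+\ell/2$. The ball meets $A(f)$, so $\mathrm{Near}(A(f),1)$ brings some $c$ to $z$ within $\ell/2$. Join these two labelings, and meet the result with itself at $(\ell,\ell)$.

**Case 4. $|B(z,\ell/2)|>s_{j+1}$, and both $B(z_j,j\rho)$ and $B(z_{j+1},j\rho)$ have at most $s_j$ vertices.** Choose $c\in A(s_{j+1})$ within distance $\ell/2$ of $z$. It is within $\ell/2+\rho/2=\tau$ of both $z_j$ and $z_{j+1}$. The labeling $L[s_j]$ brings $x$ to $z_j$ and $y$ to $z_{j+1}$, both within $R+j\rho$. By $(\star)$, the table $\mathrm{Join}(L[s_j],C[s_{j+1}])$ is at most $R+j\rho+\tau=R+\ell$ at $(x,c)$ and at $(y,c)$. Meet it with itself at $(\ell,\ell)$.

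If none of these cases applies, one of the two balls of radius $j\rho$ in Case 4 has more than $s_j$ vertices. By symmetry, assume $|B(z_j,j\rho)|>s_j$. Let $i\in\{1,\dots,j\}$ be least with $|B(z_i,i\rho)|>s_i$, and choose $c\in A(s_i)$ within distance $i\rho$ of $z_i$.

The labeling $L[s_{i-1}]$ brings $x$ to $z_{i-1}$ within $R+(i-1)\rho$. For $i>1$ this follows from the minimality of $i$, and for $i=1$ it holds because the labeling contains $L_0$. Also $d(z_{i-1},c)\le(i+1)\rho\le\tau$. So by $(\star)$, the table $J_i=\mathrm{Join}(L[s_{i-1}],C[s_i])$ satisfies
$$J_i(x,c)\le R+2i\rho.\tag{6}$$
It remains to connect $y$ to $c$.

**Case 5. $|B(z_h,\rho)|\le b$ for all $j+1\le h\le2j$.** Apply Lemma 2.3(2) along $z_{2j+1},z_{2j},\dots,z_{j+1}$. It shows that $L^*$ brings $y$ to $z_{j+1}$ within $R+j\rho$. Moreover,
$$d(z_{j+1},c)\le(j+1-i)\rho+i\rho=\tau.$$
By $(\star)$, the table $\mathrm{Join}(L^*,C[s_i])$ is at most $R+\ell$ at $(y,c)$. Meet $J_i$ with this table at $(2i\rho,\ell)$. The sum is at most $\ell+2\tau=K\ell$.

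**Case 6. $|B(z_h,\rho)|>b$ for some $j+1\le h\le2j$.** Choose $c'\in A(b)$ within distance $\rho$ of $z_h$. Then $d(z_{2j+1},c')\le(2j+2-h)\rho\le\tau$. So $J'=\mathrm{Join}(L_0,C[b])$ satisfies
$$J'(y,c')\le R+(2j+2-h)\rho.\tag{7}$$
At the midpoint we have $d(z,c)\le\ell/2$ and $d(z,c')\le(h+1)\rho-\ell/2\le\ell/2$. So by $(\star)$, the table $J''=\mathrm{Join}(C[s_i],C[b])$ satisfies
$$J''(c,c')\le(h+1)\rho.\tag{8}$$
Using two Boolean products, mark every pair for which some $c\in A(s_i)$ and $c'\in A(b)$ satisfy (6), (7) and (8). The three bounds sum to $2R+(2i+2j+3)\rho\le2R+K\ell$.

The cases are exhaustive. Every mark is witnessed by upper bounds on distances that sum to at most $2R+K\ell$. Hence the result is a marking of stretch $K$.

**Runtime analysis.** We omit logarithmic factors. The shortest-path searches in Case 1 cost $n\cdot n/T=n^{3/2-\eta}$. Building a labeling costs no more than the bound for a join that uses it. The joins cost:

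- $n(\mu f)^2=n^{3/2-\eta}$ in Case 2;
- $n\mu s_{j+1}=n^{3/2-\eta}$ in Case 3;
- at most $n\mu s_{i-1}T/s_i=n^{3/2-\eta}$, with $1\le i\le j+1$, for the tables $J_i$ and in Cases 4 and 5;
- at most $n(T/s_1)(T/b)=n^{3/2+(4j+5)\eta-\beta}$ in Case 6.

The last bound is at most $n^{3/2-\eta}$ by the first inequality of (5).

For the products, pad $X$ to size $n^{1/2+\eta}$. In Case 3 the inner dimension is $n/f$, so the exponent is
$$\bar\omega(\tfrac12+\eta)+\tfrac14+\tfrac32\eta.$$
In Case 6 the two other dimensions are at most $n/s_1$ and $n/b$, so the exponent is at most
$$\bar\omega(\tfrac12+\eta)+(4j+2)\eta+(\tfrac12-\beta-\eta).$$
These are at most $3/2-\eta$ by the third and second inequalities of (5), respectively. The products in Cases 1, 4 and 5 are no larger than those in Case 6. ∎

### 3.3 Finding the terminals

**Lemma 3.3.** *Let $0<\varepsilon<1$. In time $\tilde O(nN)$ we can either complete a $(2-\varepsilon,0)$-test for $D$, or find a set $X$ of size $\tilde O(n/N)$ such that every vertex is within distance $\varepsilon D$ of $X$.*

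*Proof.* Let $X=A(N)$, and find a vertex $v$ farthest from $X$. If $d(v,X)\le\varepsilon D$, return $X$. Otherwise $|B(v,\varepsilon D)|<N$. Probe the vertices of this ball and their neighbors, and accept if no probe stops the test.

To see that accepting is correct, note that $d(v,a)\le D$. Let $w$ be the first vertex outside the ball on a shortest $v$–$a$ path, or $w=a$ if there is none. Then $w$ is probed and $d(w,a)\le(1-\varepsilon)D$. By (1), $\Delta\le(2-\varepsilon)D$. ∎

**Proof of Theorem 1.2.** Take $N=n^{1/2-\eta}$ and $K=\frac{4j+3}{2j+1}$, and use (4) with $k=2$. Then
$$r=\varepsilon D,\qquad 2-\varepsilon=\frac{24j+19}{14j+11}.$$
Lemma 3.3 either completes the test or supplies $\tilde O(n^{1/2+\eta})$ terminals. Lemma 3.1 reduces the test to a marking with congestion $\tilde O(n^{2\eta})$, and Lemma 3.2 computes that marking. If (5) holds, the total time is $\tilde O(n^{3/2-\eta})$.

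When $\omega<\min\{2+1/j,\,5/2\}$, condition (5) holds for $\bar\omega$ close to $\omega$ and all sufficiently small $\eta>0$. Direct substitution also verifies it for the following values.

| $j$ | $\bar\omega$ | $\eta$ | Ratio | Exponent |
|---|---|---|---|---|
| 1 | 2.26 | 0.019 | $43/25$ | 1.481 |
| 3 | 2.26 | 0.001 | $91/53$ | 1.499 |
| 1 | 2.372 | 0.013 | $43/25$ | 1.487 |

Binary search over $D$ completes the proof. ∎

## 4 Overview of the general $k$ algorithm

**The basic setup.** Suppose we can afford about $N$ probes. The CGR scheme builds a sequence of covering sets. Each step divides the size of the set by $N$ and roughly doubles its covering radius. After $i$ steps the size is $n/N^i$ and the radius is $(2^i-1)\varepsilon D$. The scheme finishes when it can afford to probe the entire set.

We take $n=N^{k+\theta}$. After $k-1$ steps the set has size $N^{1+\theta}$, slightly too large to probe. The CGR scheme would take one more step and double the radius again. We stop here and apply Lemma 3.1.

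**Why large stretch suffices.** At $\varepsilon=2^{-k}$, the parameters in (4) give $2R=D$, so the two balls cover the whole path. The test can still tolerate an additive error of about $\varepsilon D$. Increasing $\varepsilon$ slightly opens a gap that is an arbitrarily small fraction of this error. Hence any finite stretch improves the ratio.

**Marking.** We use a Thorup–Zwick hierarchy with $O(k)$ levels. Starting at the midpoint of the gap, we grow a ball until its growth slows. A sampled vertex in that ball then appears in a short list at each end of the gap.

After thinning, each vertex is near only $\tilde O(N^\theta)$ terminals. The matrix connecting terminals to sampled vertices is therefore sparse, and multiplying it by its transpose marks the required pairs. The cost of this product determines how large $\theta$ can be.

## 5 The main theorem for general $k$

Fix $\theta$ as in Theorem 1.1. Since $\omega\ge2$, we have $\theta<1/3$. The hypothesis on $\theta$ lets us choose $\bar\omega>\omega$ and $\zeta>0$, independently of $k$, with
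$$\theta+\zeta+(1+\theta)\frac{\bar\omega-1}2\le1.\tag{9}$$
Put
$$N=n^{1/(k+\theta)},\qquad H=\lceil(k+\theta)/\zeta\rceil,\qquad K=2H,$$
and define $\varepsilon,r,R,\ell$ by (4).

### 5.1 Finding the terminals

The next lemma is the CGR argument, stopped early. We include its proof for completeness.

**Lemma 5.1.** *In time $\tilde O(nN)$ we can either complete a $(2-\varepsilon,W)$-test for $D$, or find a set $X$ of size $\tilde O(N^{1+\theta})$ such that every vertex is within distance $r$ of $X$.*

*Proof.* For $0\le i\le k-1$, let $X_i=A(N^i)$ and $r_i=(2^i-1)\varepsilon D$. Then $r_{i+1}=2r_i+\varepsilon D$ and $r_{k-1}=r$. Find a farthest vertex from each $X_i$. If every vertex is within $r$ of $X_{k-1}$, return this set.

Otherwise, since $X_0=V$, there is an index $i$ such that every vertex is within $r_i$ of $X_i$, but some vertex $v$ has $d(v,X_{i+1})>r_{i+1}$. By Lemma 2.1, the ball $B(v,r_{i+1})$ has fewer than $N^{i+1}$ vertices, and so contains $\tilde O(N)$ vertices of $X_i$. Probe these and $v$, and accept if no probe stops the test.

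We check that accepting is correct. We have $d(v,a)\le D$. Let $w$ be the last vertex on a shortest $v$–$a$ path with $d(v,w)\le r_i+\varepsilon D$. Choose $c\in X_i$ within distance $r_i$ of $w$. Then $d(v,c)\le r_{i+1}$, so $c$ is probed.

- If $w=a$, then $d(c,a)\le r_i\le r\le(1-\varepsilon)D$.
- If $w\ne a$, then $d(v,w)>r_i+\varepsilon D-W$, and so $d(c,a)\le r_i+D-d(v,w)\le(1-\varepsilon)D+W$.

In either case (1) gives $\Delta\le(2-\varepsilon)D+W$. ∎

### 5.2 Marking with stretch $O(k)$

We use the usual split of a sparse product into light and heavy columns [YZ05, KSV06].

**Lemma 5.2.** *Let $M$ be a Boolean matrix with $p$ rows, given as a list of its $E$ nonzero entries. Then $MM^{\mathsf T}$ can be computed in time $\tilde O(Ep^{(\bar\omega-1)/2}+p^{\bar\omega})$.*

*Proof.* Put $g=p^{(\bar\omega-1)/2}$. For columns with at most $g$ nonzero entries, enumerate all pairs of such entries, in total time $\tilde O(Eg)$. At most $E/g$ columns remain. They can be handled by $\lceil E/(gp)\rceil$ square products. ∎

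**Lemma 5.3.** *If $|X|=\tilde O(N^{1+\theta})$ and $\mu=\tilde O(N^\theta)$, then a marking of stretch $2H$ can be computed in time $\tilde O(nN)$.*

*Proof.* Put $\sigma=N^\zeta$, so that $\sigma^H\ge n$. The algorithm has two steps.

1. Compute $\mathrm{Join}(L[1],L[1])$ and mark the pairs whose entry is at most $2R+\ell$.
2. For each $0\le i<H$, compute $J_i=\mathrm{Join}(L_0,\mathrm{Near}(A(\sigma^i),q))$. Here $q=\tilde O(\sigma)$ is the bound from Lemma 2.1 for balls with at most $\sigma^{i+1}$ vertices. Let $M_i(x,c)=1$ exactly when $J_i(x,c)\le R+H\ell$. Mark the nonzero entries of $M_iM_i^{\mathsf T}$.

**Correctness.** Every marked pair is at distance at most $2R+2H\ell$. Conversely, suppose $d(x,y)\le2R+\ell$, and let $z=z(\ell/2)$. If $B(z,\ell/2)$ is empty, then $L[1]$ brings both terminals to $z$ within $R+\ell/2$, and Step 1 marks them.

Otherwise, let $i\ge0$ be least with
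$$|B(z,(i+\tfrac32)\ell)|\le\sigma^{i+1}.$$
Since $\sigma^H\ge n$, we have $i<H$. Also $|B(z,(i+\frac12)\ell)|\ge\sigma^i$. For $i\ge1$ this follows from minimality, and for $i=0$ it holds because the ball is nonempty. So some $c\in A(\sigma^i)$ is within distance $(i+\frac12)\ell$ of $z$.

The ball $B(z(0),(i+1)\ell)$ contains $c$ and lies inside $B(z,(i+\frac32)\ell)$. It therefore contains at most $q$ vertices of $A(\sigma^i)$. By Lemma 2.3, $c$ is brought to $z(0)$ within $(i+1)\ell$, and hence
$$J_i(x,c)\le R+(i+1)\ell\le R+H\ell.$$
The same argument at $z(\ell)$ gives this bound for $J_i(y,c)$. So Step 2 marks the pair.

**Runtime analysis.** Step 1 costs $\tilde O(nN^{2\theta})\le\tilde O(nN)$. Each join in Step 2 costs $\tilde O(nN^{\theta+\zeta})$, and this also bounds the number of nonzero entries of $M_i$. By Lemma 5.2, each product costs
$$\tilde O\big(nN^{\theta+\zeta+(1+\theta)(\bar\omega-1)/2}+N^{(1+\theta)\bar\omega}\big).$$
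The first term is $\tilde O(nN)$ by (9). Inequality (9) also gives $(1+\theta)\bar\omega\le3-\theta\le k+\theta+1$, so the second term is at most $nN$. ∎

### 5.3 Completing the proof

**Proof of Theorem 1.1.** Apply Lemma 5.1. If it does not complete the test, it supplies $\tilde O(N^{1+\theta})$ terminals. Lemma 3.1 then reduces the test, in time $\tilde O(nN)$, to a marking with congestion $\tilde O(N^\theta)$. Lemma 5.3 computes this marking within the same time.

We obtain a $(2-\varepsilon,W)$-test running in time $\tilde O(n^{1+1/(k+\theta)})$. For $k=2$, use Lemma 3.3 in place of Lemma 5.1 to obtain a $(2-\varepsilon,0)$-test.

Since $\zeta$ does not depend on $k$, we have $K=2H\le k/c$ for a constant $c=c(\theta)\in(0,1)$. Therefore
$$\varepsilon=\frac1{2^k-1/K}\ \ge\ \frac1{2^k-c/k}.$$
Binary search over $D$, together with $n=O(m)$, gives the theorem. ∎

## References

- **[ACIM99]** D. Aingworth, C. Chekuri, P. Indyk, R. Motwani. Fast estimation of diameter and shortest paths (without matrix multiplication). *SIAM J. Comput.*, 1999.
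- **[ADLV23]** A. Abboud, M. Dalirrooyfard, R. Li, V. Vassilevska Williams. On diameter approximation in directed graphs. *ESA*, 2023.
- **[ADV+25]** J. Alman, R. Duan, V. Vassilevska Williams, Y. Xu, Z. Xu, R. Zhou. More asymmetry yields faster matrix multiplication. *SODA*, 2025.
- **[BK10]** S. Baswana, T. Kavitha. Faster algorithms for all-pairs approximate shortest paths in undirected graphs. *SIAM J. Comput.*, 2010.
- **[Bon21]** É. Bonnet. 4 vs 7 sparse undirected unweighted Diameter is SETH-hard at time $n^{4/3}$. *ICALP*, 2021.
- **[BRS+18]** A. Backurs, L. Roditty, G. Segal, V. Vassilevska Williams, N. Wein. Towards tight approximation bounds for graph diameter and eccentricities. *STOC*, 2018.
- **[CGR16]** M. Cairo, R. Grossi, R. Rizzi. New bounds for approximating extremal distances in undirected graphs. *SODA*, 2016.
- **[CLR+14]** S. Chechik, D. Larkin, L. Roditty, G. Schoenebeck, R. Tarjan, V. Vassilevska Williams. Better approximation algorithms for the graph diameter. *SODA*, 2014.
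- **[CZ01]** E. Cohen, U. Zwick. All-pairs small-stretch paths. *J. Algorithms*, 2001.
- **[DLV21]** M. Dalirrooyfard, R. Li, V. Vassilevska Williams. Hardness of approximate diameter: now for undirected graphs. *FOCS*, 2021.
- **[DW21]** M. Dalirrooyfard, N. Wein. Tight conditional lower bounds for approximating diameter in directed graphs. *STOC*, 2021.
- **[KRQV26]** Y. Kirkpatrick, L. Roditty, R. Qi, V. Vassilevska Williams. New diameter approximations via distance oracle techniques. arXiv:2604.27142, 2026.
- **[KSV06]** H. Kaplan, M. Sharir, E. Verbin. Colored intersection searching via sparse rectangular matrix multiplication. *SoCG*, 2006.
- **[Li21]** R. Li. Settling SETH vs. approximate sparse directed unweighted diameter (up to (NU)NSETH). *STOC*, 2021.
- **[Ope26]** OpenAI. An upper bound of 9/4 for the matrix multiplication exponent. Preprint, 2026.
- **[Pas26]** R. Pass. Matrix multiplication from polynomial packings: a constructive and elementary proof of $\omega\le9/4$. arXiv:2610.28627, 2026.
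- **[PR14]** M. Pătraşcu, L. Roditty. Distance oracles beyond the Thorup–Zwick bound. *SIAM J. Comput.*, 2014.
- **[RTZ05]** L. Roditty, M. Thorup, U. Zwick. Deterministic constructions of approximate distance oracles and spanners. *ICALP*, 2005.
- **[RV13]** L. Roditty, V. Vassilevska Williams. Fast approximation algorithms for the diameter and radius of sparse graphs. *STOC*, 2013.
- **[TZ01]** M. Thorup, U. Zwick. Compact routing schemes. *SPAA*, 2001.
- **[TZ05]** M. Thorup, U. Zwick. Approximate distance oracles. *J. ACM*, 2005.
- **[YZ05]** R. Yuster, U. Zwick. Fast sparse matrix multiplication. *ACM Trans. Algorithms*, 2005.
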